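# Transition Maps and Descent for Algebraic Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A descent datum for a ring map $A\to B$ is an algebraic space over $B$ with a transition map identifying its fibres. It is *effective* if it comes from an algebraic space over $A$. Artin proved effectivity when $B$ is faithfully flat and finitely presented. We settle the question whether algebraic spaces satisfy descent along all faithfully flat maps, that is, fpqc descent. They do not: we construct a non-effective datum which is smooth of relative dimension one. We then determine all ring maps of effective descent for *quasi-separated* algebraic spaces. They are exactly the pure maps, with no flatness or finiteness assumption on the map and no finite type assumption on the spaces. Our transition maps resemble the local transition terms that Almeida and De Berardinis introduced in modal logic.

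## 1 Introduction

Algebraic geometry has long relied on constructing an object over a cover of the base and then descending it. For schemes this can fail even along étale covers, and algebraic spaces repair that failure. For a faithfully flat ring map $A\to B$, descent consists of two claims:

1. **Descent of morphisms** says that a morphism over $B$ which respects the gluing data is defined over $A$. Gabber proved this for all algebraic spaces [17, Tag 0APL].
2. **Descent of objects** says that a space over $B$ with gluing data is defined over $A$. Artin proved this when $B$ is finitely presented over $A$ [6], [17, Tag 0ADV].

Whether the second claim holds without finite presentation is the question of fpqc descent for algebraic spaces. The closest results we know concern the covers that occur in formal gluing. Following Moret-Bailly [13], Hall and Rydh glued locally finitely presented spaces along flat Mayer–Vietoris squares over G-rings [10, Theorem B]. Achinger and Youcis treated Beauville–Laszlo gluing over excellent bases [1]. One cannot simply form a quotient, since a quasi-compact flat equivalence relation need not have an algebraic quotient [17, chapter *Examples*].

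A broader question asks which ring maps are of effective descent. For affine schemes the answer is the *pure* maps, by a theorem of Joyal and Tierney (see [12]). The resulting topology, finer than the fpqc topology, is studied in [4, 11].

Almeida and De Berardinis [2] met a similar situation in modal logic. They encode a descent datum by finitely many *local transition terms*, subject to compatibility, identity and cocycle laws. Effectivity then amounts to finding explicit invariants that define the quotient. For $\mathsf{S5}$ they obtain these invariants by lifting a greatest admissible object, although general equivalence relations there are not effective.

In this paper we present descent data in the same form. Since a transition map obeys finitely many laws, it survives approximation. For the same reason, lifting an invariant function becomes a finite linear problem, which purity solves. We pass to a cover on which all the relevant invariants lift, construct affine charts there, and come back down. We obtain that **a ring map is of effective descent for quasi-separated algebraic spaces if and only if it is pure** (Theorem 5.6). We also show that **fpqc descent fails for algebraic spaces in general** (Theorem 5.2).

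Section 2 collects the results we quote. Section 3 defines descent data and gives criteria for effectivity. Section 4 draws the consequences of the finite character of transition maps. Section 5 contains the counterexample and the main theorem.

## 2 Algebra and Geometry

A *space* is an algebraic space in the sense of [17], with no separation condition. We write *qs* for quasi-separated, and *qcqs* for quasi-compact and quasi-separated. We fix a ring map $A\to B$, and put $S=\operatorname{Spec}A$ and $S'=\operatorname{Spec}B$.

**Notation 2.1.** The ring of functions on a space $Y$ is $\Gamma(Y)$. When $t\in\Gamma(Y)$ is fixed, $Y_n$ is the zero locus of $t^n$, and $Y^\circ$ is the open subspace where $t$ is invertible.

**Definition 2.2 (Pure map).** The map $A\to B$ is *pure* if $M\to M\otimes_AB$ is injective for every $A$-module $M$.

Faithfully flat maps are pure, and purity is stable under base change. If $A\to C\to B$ is pure, so is $A\to C$. A *v-cover* is a universally subtrusive morphism [14]. For a quasi-compact morphism, this means that every map from a valuation ring to the target lifts after an extension of valuation rings.

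**Lemma 2.3.** *Let $A\to B$ be pure.*

1. *If $L\colon M\to N$ is $A$-linear and $v\otimes1$ lies in the image of $L\otimes B$, then $v$ lies in the image of $L$.*
2. *If $O$ is a valuation ring over $A$, the quotient of $B\otimes_AO$ by its $O$-torsion is faithfully flat over $O$. Hence $S'\to S$ is a v-cover.*

*Proof.* For (1), apply purity to $\operatorname{coker}L$. In (2), the quotient is torsion-free, hence flat. If it is not faithfully flat, then $1=mb+\tau$, where $m\in O$ is a non-unit and $a\tau=0$ for some $0\ne a\in O$. Then $a=amb$, so $a\in amO$ by purity. This is impossible. ∎

We will use the following results.

- **(F1)** [12], [17, Tag 08WE]. Pure maps are of effective descent for modules and algebras. Flatness and finite presentation descend along them.
- **(F2)** [6], [17, Tag 04S6]. The quotient of a space by a flat, locally finitely presented equivalence relation is a space.
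- **(F3)** [16]. Every qcqs space is affine over a qs space of finite type over $\mathbb Z$. Let $Y$ be a cofiltered limit of qcqs spaces with affine transition morphisms. Then finitely presented $Y$-spaces, morphisms between them, and equalities of such morphisms come from a finite stage. So do the properties of being étale, surjective, or an affine scheme.
- **(F4)** [14, §§3 and 5]. Finitely presented v-covers are of effective descent for finitely presented étale morphisms. A finitely presented v-cover of $S$ is refined by a finite affine open cover of a scheme that is proper, surjective and finitely presented over $S$.
- **(F5)** [15]. An unramified morphism $H\to Y$ factors as a closed immersion $H\to E$ followed by an étale morphism $E\to Y$, with $E\setminus H\cong Y$.
- **(F6)** [3, Theorem 1.2]. If $H$ is an affine closed subspace of a qs space $E$, there is an affine scheme $V$, étale over $E$, with $V\times_EH\cong H$.
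- **(F7)** [7, Theorem 1.5]. For qcqs spaces $Z,W$, morphisms $Z\to W$ are equivalent to exact symmetric monoidal functors of $\infty$-categories $\operatorname{Perf}(W)\to\operatorname{Perf}(Z)$.
- **(F8)** [10, Theorems C and E]. Let $t\in\Gamma(W)$, and let $Z\to W$ induce isomorphisms $Z_n\cong W_n$ for all $n$. Then an étale $W$-space is the same as étale spaces over $Z$ and $W^\circ$ with an isomorphism over $Z^\circ$. If $t$ is a non-zero-divisor on both $Z$ and $W$, then $W$ is the pushout of $Z\leftarrow Z^\circ\to W^\circ$ in the category of all spaces.

A pure $A$-algebra is a filtered colimit of finitely presented pure ones. By (F3), the first assertion of (F4) therefore holds for a pure map and all its base changes.

We identify sheaves on the small étale site of $Y$ with spaces étale over $Y$. We also use that, for a quasi-compact surjection $Z\to Y$, the space $Y$ is quasi-compact or qs whenever $Z$ is. In particular $Y$ is qcqs if $Y_1$ and $Y^\circ$ are.

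**Lemma 2.4.** *Let $t\in\Gamma(Y)$, and suppose $Y_1$ is affine. Then every $Y_n$ is affine. If also $Y^\circ$ is affine and $\Gamma(Y)\to\Gamma(Y_1)$ is onto, then $Y$ is affine.*

*Proof.* A qcqs space is affine if all its quasi-coherent sheaves have vanishing $H^1$ [17, Tag 07V6]. A quasi-coherent sheaf killed by $t^n$ has a finite filtration by sheaves on $Y_1$, so it is acyclic. This proves the first claim.

For the second, $Y$ is qcqs, so all $t$-power torsion quasi-coherent sheaves are acyclic. It suffices to treat a $t$-torsion-free sheaf $\mathcal F$. As $Y^\circ$ is affine, $H^1(Y,\mathcal F)$ is the cokernel of
$$\Gamma(\mathcal F[1/t])\to\Gamma(\mathcal F[1/t]/\mathcal F).$$
Choose global sections $e_i$ of $\mathcal F$ generating it on $Y^\circ$. The maps $\mathcal O/t^n\to\mathcal F[1/t]/\mathcal F$ given by $a\mapsto ae_i/t^n$ are jointly surjective. They remain so on global sections, because torsion sheaves are acyclic. Finally $\Gamma(Y)\to\Gamma(Y_n)$ is onto, since it is onto modulo the nilpotent element $t$. So the cokernel vanishes. ∎

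## 3 Descent data and equivalence relations

We present descent data in the form used in [2].

**Definition 3.1 (Local transition map).** Let $f\colon X'\to S'$ be a space. A *local transition map* is a morphism $\xi\colon X'\times_SS'\to X'$ satisfying, on points with values in any $S$-scheme:

1. (Compatibility) $f(\xi(x,b))=b$;
2. (Identity) $\xi(x,f(x))=x$;
3. (Cocycle) $\xi(\xi(x,b),b')=\xi(x,b')$.

The pair $X=(X',\xi)$ is a *datum*. Morphisms of data are $S'$-morphisms commuting with the transition maps.

Put $X''=X'\times_SS'$. The projection and $\xi$ define an equivalence relation $X''\rightrightarrows X'$. The involution $(x,b)\mapsto(\xi(x,b),f(x))$ exchanges these two maps, so both are affine. A function on $X'$, or a subspace of $X'$, is *invariant* if its two pullbacks to $X''$ agree. We write $\Gamma(X)$ for the ring of invariant functions.

A datum, or a morphism of data, has a property if its underlying space or morphism has it. Fibre products, and limits along affine morphisms, are computed on underlying spaces. For $t\in\Gamma(X)$ we have data $X_n$ and $X^\circ$.

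A space $Y$ over $S$ gives a datum with underlying space $Y'=Y\times_SS'$ and transition map $((y,b),b')\mapsto(y,b')$. We denote this datum again by $Y$.

**Definition 3.2 (Effective datum).** A datum is *effective* if it is isomorphic to the datum of a space over $S$.

For an $A$-algebra $C$, put $X_C=X\times_S\operatorname{Spec}C$. The involution above identifies $X_B$ with the datum of the $S$-space $X'$. Thus $X_B$ is always effective.

For the rest of this section and in Section 4, $A\to B$ is pure.

**Proposition 3.3.**

1. *If $T,Y$ are spaces over $S$ and $Y$ is qs, every morphism of data $T\to Y$ comes from a unique morphism of spaces.*
2. *If $Y$ is an effective qs datum and $X\to Y$ is affine, or étale of finite presentation, then $X$ is effective. An affine datum is an affine scheme.*
3. *A qs datum $X$ is effective if it admits a jointly surjective family of étale morphisms from effective qs data. It is also effective if it admits an affine, flat, finitely presented surjection from an effective datum.*

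*Proof.* Part (2) follows from (F1), applied étale locally on $Y$, and from (F4).

For (1), we may assume that $T$ is affine and $Y$ is qcqs. A morphism of data is an invariant $S$-morphism $g\colon T'\to Y$. The case of affine $Y$ is (F1), and the quasi-affine case follows because $T'\to T$ is surjective.

In general, choose an étale cover $V\to Y$ by an affine scheme. By (F4), $g^*V$ descends to a unique étale cover $U\to T$. Since $V\times_YV$ is quasi-affine, the induced maps $U'\to V$ and $(U\times_TU)'\to V\times_YV$ descend uniquely. They define a morphism $T\to Y$ inducing $g$. Any morphism inducing $g$ gives the same $U$ and the same two maps, which proves uniqueness.

For (3), in the first case refine the family to one of affine schemes, and let $P$ be their disjoint union. In the second case let $P$ be the source of the surjection. By (2), $R=P\times_XP$ is effective. By (1), $R\rightrightarrows P$ is an equivalence relation of spaces, and by (F1) it is flat and locally finitely presented. So $Y=P/R$ is a space by (F2). We have $Y'=P'/R'=X'$, and both transition maps are induced by that of $P'$. ∎

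From now on we identify an effective qs datum with its space.

## 4 Local transition maps and effective descent

### 4.1 Finite character

**Lemma 4.1.** *Let $X=\varprojlim X^\lambda$ be a cofiltered limit of qcqs data with affine transition morphisms. If $X$ is effective, so is some $X^\lambda$.*

*Proof.* Choose an étale cover $U\to X$ by an affine scheme. By (F3), $U'$ comes from an affine étale cover of some $(X^\lambda)'$. The transition map of $U$ is an isomorphism between two finitely presented $X''$-spaces, and its laws are finitely many equalities of morphisms. By (F3) again, the map and its laws are defined at some finite stage. Apply Proposition 3.3. ∎

**Lemma 4.2.** *Every qs datum is a union of quasi-compact open subdata.*

*Proof.* Let $x$ be a point of $X'$. Its equivalence class is quasi-compact, so it lies in a quasi-compact open $W\subseteq X'$. The set $\Omega=\xi^{-1}(W)\subseteq X'\times_SS'$ is a quasi-compact open containing the fibre over $x$. By (Cocycle), it is invariant for the datum $X_B$.

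Write $B$ as a filtered colimit of finitely presented algebras $B_\lambda$. For large $\lambda$, the set $\Omega$ comes from an invariant quasi-compact open in $X_{B_\lambda}'$ containing the fibre over $x$. By (F4), there is a proper, surjective, finitely presented $T\to S$ with a finite affine open cover whose members map to $\operatorname{Spec}B_\lambda$ over $S$. Pulling back to these members and taking the union gives an invariant quasi-compact open $\Omega_T\subseteq X'\times_ST$ containing the fibre over $x$.

Let $p\colon X'\times_ST\to X'$ be the projection, and consider the set of points whose whole $p$-fibre lies in $\Omega_T$. It contains $x$, is invariant, and is open because $p$ is proper. It lies in the quasi-compact set $p(\Omega_T)$ and is locally constructible by Chevalley's theorem. Hence it is quasi-compact. ∎

### 4.2 Lifting invariants

Let $p\colon W\to X$ be a morphism of data which is representable by schemes and proper, and let $M\to W$ be étale. By proper base change for sheaves of sets, the pushforward $p_*M'$ commutes with every base change on $X'$. It therefore inherits a transition map, and defines an étale morphism of data $p_*M\to X$.

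**Lemma 4.3.** *Let $X$ be a qcqs datum, and let $t\in\Gamma(X)$ be such that $X_1$ is affine. For every $g\in\Gamma(X_1)$ there are a $\mathbb G_a$-torsor $P\to X$ in the category of data and a function in $\Gamma(P)$ which restricts to $g$ on $P_1$.*

*Proof.* We look for a torsor $P$ with a function $F$ such that $F(p+w)=F(p)+tw$ and $F\equiv g \pmod t$.

If $X$ is a space, such pairs are classified by the lifts of $g$ to $H^0(X,[\mathcal O\xrightarrow{t}\mathcal O])$, where the complex lies in degrees $-1,0$. The obstruction to lifting lies in $H^2(X,\ker t)$. This group vanishes because $\ker t$ is quasi-coherent on the affine scheme $X_1$.

In general, choose an étale cover $U\to X'$ by an affine scheme, and regard it as a morphism of data $U\to X_B\to X$. The fibre products $U^{(2)}=U\times_XU$ and $U^{(3)}=U\times_XU\times_XU$ are qcqs spaces. Indeed, $U^{(2)}\rightrightarrows U$ is the pullback of $X''\rightrightarrows X'$ to $U$. By étale descent, a pair $(P,F)$ with a trivialization of $P$ over $U$ is the same as functions $h\in\Gamma(U)$ and $c\in\Gamma(U^{(2)})$ with
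$$h\equiv g\pmod t,\qquad p_2^*h-p_1^*h=tc,\qquad p_{12}^*c+p_{23}^*c=p_{13}^*c. \tag{$*$}$$

Choose affine étale covers of $U^{(2)}$ and of the self-overlap of that cover. Choose also an affine étale cover of $U^{(3)}$ on which the three projections lift to the cover of $U^{(2)}$. Then $(*)$, together with the gluing condition for $c$, becomes an equation $L(v)=v_0$. Here $L$ is an $A$-linear map between finite products of coordinate rings of affine schemes.

Tensoring with $B$ gives the corresponding equation for $U_B\to X_B$. Now $X_B$ is a space, so it carries a pair $(P,F)$, and $P$ is trivial over the affine scheme $U_B$. Thus the equation is solvable over $B$. By Lemma 2.3(1), it is solvable over $A$. ∎

**Proposition 4.4.** *Let $X$ be a qcqs datum, and let $t\in\Gamma(X)$ be such that $X_1$ is effective. There is a qcqs datum $P\to X$ such that:*

1. *$P_1$ is affine and $\Gamma(P)\to\Gamma(P_1)$ is onto;*
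2. *$P\to X$ is an affine morphism followed by a finitely presented étale morphism;*
3. *if $P$ is effective, so is $X$.*

*Proof.* Let $U\to X_1$ be an étale cover by an affine scheme, and let $i\colon X_1\to X$ be the inclusion. Put $P^0=i_*U$. This is an étale cover of $X$ with $(P^0)_1=U$ and $(P^0)^\circ=X^\circ$, so it is qcqs.

Given $P^r$, let $P^{r+1}$ be the fibre product over $P^r$ of the torsors of Lemma 4.3, one for each $g\in\Gamma((P^r)_1)$. Then $P=\varprojlim P^r$ satisfies (1) and (2).

Suppose $P$ is effective. By Lemma 4.1, some $P^{r+1}$ is effective, and hence so is some finite fibre product of torsors over $P^r$. By Proposition 3.3(3), $P^r$ is effective. Repeating this, we reach $P^0$ and then $X$. ∎

## 5 Descent for algebraic spaces

### 5.1 A non-effective datum

Let $k$ be an algebraically closed field of characteristic zero, and put $O=\bigcup_nk[[t^{1/n}]]$. This is a valuation ring of rank one whose maximal ideal satisfies $\mathfrak m=\mathfrak m^2$. For a faithfully flat $O$-algebra $Q$, put
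$$\overline Q=Q/\mathfrak mQ,\qquad Q_!=O+\mathfrak mQ\subseteq Q.$$
Then $\mathfrak mQ_!=\mathfrak mQ$, and the special fibre of $Q_!$ is $\operatorname{Spec}k$. This is the construction $(-)_{!!}$ of almost ring theory [9]. We use it to contract a loop to a point without losing flatness.

Consider
$$C=O[x,y]/\big(y(y-x^2+1)-t\big),\qquad C^{(1)}=C[\tfrac1{x+1}]\times C[\tfrac1{x-1}],$$
and let $C^{(m)}$ be the $m$-th tensor power of $C^{(1)}$ over $C$. The corresponding hypersurface over each $k[[t^{1/n}]]$ is regular away from two closed points, so $C$ is a normal domain.

The special fibre $\operatorname{Spec}\overline C$ consists of a line and a parabola meeting at $x=\pm1$. Both members of its Zariski cover $\overline{C^{(1)}}$ are connected, while their overlap has two components. Taking the value $0$ on one component and $1$ on the other defines a Čech cocycle $\epsilon\colon\operatorname{Spec}\overline{C^{(2)}}\to\mathbb Z$. Its class $\alpha\in H^1_{\text{ét}}(\overline C,\mathbb Z)$ is nonzero.

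In this subsection we take $A=C_!$ and $B=C^{(1)}_!$.

**Lemma 5.1.** *The map $A\to B$ is faithfully flat, and $B^{\otimes_Am}=C^{(m)}_!$.*

*Proof.* The $A$-module $\mathfrak mC=\mathfrak mA\cong\mathfrak m\otimes_OA$ is flat. The $C$-module $C^{(1)}/C$ is flat, hence a filtered colimit of finite free modules. So $B/A\cong\mathfrak m\otimes_O(C^{(1)}/C)$ is a filtered colimit of finite sums of copies of $\mathfrak mC$. It is therefore flat over $A$, which proves the first claim.

It follows that $B^{\otimes m}$ is $t$-torsion-free. So it is the subring of $B^{\otimes m}[1/t]=C^{(m)}[1/t]$ generated by the $m$ copies of $B$. This subring is $C^{(m)}_!$ because $\mathfrak m^m=\mathfrak m$. ∎

Let $j$ and $i$ denote the inclusions of the generic and special fibres. The étale group scheme $j_!\mathbb Z$ over $O$ has generic fibre $\mathbb Z$ and trivial special fibre. The map $n\mapsto nt$ is a monomorphism $j_!\mathbb Z\to\mathbb G_a$, so
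$$G=\mathbb G_a/j_!\mathbb Z$$
is a smooth commutative group space of relative dimension one. It is not qs. We have a morphism of exact sequences
$$\begin{array}{ccccccccc}0&\to&j_!\mathbb Z&\to&\mathbb Z&\to&i_*\mathbb Z&\to&0\\&&\|&&\downarrow{\scriptstyle t}&&\downarrow{\scriptstyle\psi}\\0&\to&j_!\mathbb Z&\to&\mathbb G_a&\to&G&\to&0.\end{array}\tag{D}$$

**Theorem 5.2.** *There is a non-effective datum for the faithfully flat map $A\to B$ whose underlying space is $G\times_OB$. Hence algebraic spaces do not satisfy fpqc descent.*

*Proof.* Let $Q$ be faithfully flat over $O$, and write hats for $t$-adic completions. A locally constant function $e\colon\operatorname{Spec}\overline Q\to\mathbb Z$ extends uniquely to $\operatorname{Spec}\widehat Q$. Since $tQ\subseteq Q_!\subseteq Q$, we have $te\in\widehat{Q_!}$ and $\widehat{Q_!}[1/t]=\widehat Q[1/t]$. The class of $te$ in $G(\widehat{Q_!})$ vanishes after inverting $t$.

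By (F8), there is a unique $\varphi(e)\in G(Q_!)$ which vanishes over $Q_![1/t]$ and equals the class of $te$ over $\widehat{Q_!}$. Uniqueness shows that $\varphi$ is additive and natural in $Q$. It also shows that the image of $\varphi(e)$ in $G(Q)$ is $\psi(e)$.

By Lemma 5.1, $\varphi(\epsilon)\in G(B\otimes_AB)$ is a cocycle. So
$$\xi((g,b),b')=\big(g+\varphi(\epsilon)(b,b'),\,b'\big)$$
is a local transition map on $G\times_OB$.

Suppose this datum comes from a space $X$ over $A$. Then $X$ is smooth and surjective over $A$, since these properties are fpqc local. So $X$ has a section over some étale $A$-algebra $A_e$ with $A_e/\mathfrak mA_e=k$. This section makes $\varphi(\epsilon)$ a coboundary over $A_e$.

Put $C_e=C\otimes_AA_e$. This ring is étale over $C$ and has special fibre $\overline C$. Passing from $B$ to $C^{(1)}$, we find that $\psi(\alpha)=0$ in $H^1_{\text{ét}}(C_e,G)$. By (D), the boundary of $\alpha$ in $H^2_{\text{ét}}(C_e,j_!\mathbb Z)$ vanishes, so $\alpha$ lifts to $H^1_{\text{ét}}(C_e,\mathbb Z)$. That group is zero, because $C_e$ is a finite product of normal domains. This contradicts $\alpha\neq0$. ∎

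### 5.2 Algebraization

We now prove two lemmas about spaces. They will play the role that Artin's contraction theorem [5] plays for spaces of finite type.

**Lemma 5.3.** *Let $W$ be a qcqs space with functions $s,t$, where $t$ is a non-zero-divisor. Let $(x:y)\colon W\to\mathbb P^1$ satisfy $tx=sy$. Suppose each $W_n$ is, over $\mathbb P^1$, a closed subscheme of the projective line over some ring. Put $R=\varprojlim\Gamma(W_n)$.*

*Then $R$ is $t$-torsion-free and $R/t^n=\Gamma(W_n)$. Moreover, there is a morphism $\gamma\colon Z\to W$ inducing isomorphisms $Z_n\cong W_n$, with $Z^\circ=\operatorname{Spec}R[1/t]$, such that $\gamma^*\colon\Gamma(W)\to\Gamma(Z)=R$ is the natural map.*

*Proof.* Quasi-coherent sheaves on a projective line over a ring have no $H^2$. Hence $H^1(W_n,\mathcal O(d))=0$ for $d\ge-1$. For such $d$, put $P_d=\varprojlim_n\Gamma(W_n,\mathcal O(d))$.

The exact sequences $0\to\mathcal O_{W_m}\xrightarrow{t^n}\mathcal O_{W_{m+n}}\to\mathcal O_{W_n}\to0$ show that these inverse systems are surjective. They also show that $P_d$ is $t$-torsion-free with $P_d/t^n=\Gamma(W_n,\mathcal O(d))$. In the same way, the Koszul complexes of $(x^m,y^m)$ give exact sequences
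$$0\to P_d\to P_{d+m}^{\oplus2}\to P_{d+2m}\to0\qquad(d\ge-1,\ m\ge1).\tag{K}$$

Taking $m=1$ shows that $P=\bigoplus_{d\ge0}P_d$ is a quotient of $R[x,y]$. Put $Z=\operatorname{Proj}P\subseteq\mathbb P^1_R$, so that $Z_n=W_n$. The colimit of (K) over $m$ is the augmented Čech complex of $\mathcal O_Z(d)$. Hence $R\Gamma(Z,\mathcal O(d))=P_d$ for $d\ge-1$. Since $tx=sy$, the scheme $Z^\circ$ is closed in $\operatorname{Spec}R[1/t]$. Its ring of functions is $\Gamma(Z)[1/t]=R[1/t]$, so the two coincide.

We claim that $\operatorname{Perf}(Z)\simeq\varprojlim\operatorname{Perf}(Z_n)$. Beilinson's generator $\mathcal O\oplus\mathcal O(1)$ generates the derived categories of $Z$ and $Z_n$, since these schemes are affine over $\mathbb P^1$. Its derived endomorphisms on $Z$ form an ordinary $t$-adically complete ring $E$, and on $Z_n$ they form $E/t^n$. So we must show $\operatorname{Perf}(E)\simeq\varprojlim\operatorname{Perf}(E/t^n)$.

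The usual commutative proof (see [7, §4]) applies. Full faithfulness holds because $E=R\varprojlim E/t^n$. Let $(K_n)$ be a compatible system, where $K_1$ has projective amplitude in $[a,b]$. The maps $H^b(K_{n+1})\to H^b(K_n)$ are onto, so generators of $H^b(K_1)$ lift to a morphism from a finite free system placed in degree $b$. If $a<b$, its cone has amplitude in $[a,b-1]$ modulo $t$, and we use induction. If $a=b$, lift the projective module $H^b(K_1)$ to $E$ and map the lift to the system. This map is an isomorphism modulo $t$, hence modulo every $t^n$. The claim follows.

By (F7), $\operatorname{Hom}(Z,W)=\varprojlim\operatorname{Hom}(Z_n,W)$. The inclusions $Z_n=W_n\to W$ therefore define $\gamma$. The description of $\gamma^*$ can be checked modulo each $t^n$. ∎

**Lemma 5.4.** *Let $R$ be $t$-torsion-free and $t$-adically complete, and put $\Lambda=R[1/t]$. Let $g\colon\operatorname{Spec}\Lambda\to Y$ be a morphism to a qcqs space such that $\Gamma(Y)\to\Lambda$ has dense image. Then $g$ factors through an affine scheme étale over $Y$.*

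*Proof.* By (F3), choose an affine morphism $Y\to Y^*$ with $Y^*$ qs and of finite type over $\mathbb Z$. The map $\operatorname{Spec}\Lambda\to Y^*$ factors through $H=\operatorname{Spec}\mathbb Z[\lambda_1,\dots,\lambda_r]$ for some $\lambda\in\Lambda^r$. The morphism $H\to Y^*\times\mathbb A^r$ is a monomorphism of finite type, hence unramified.

Factor it through $E$ as in (F5). The space $E$ is qs, because $H\sqcup(Y^*\times\mathbb A^r)\to E$ is a quasi-compact surjection. Apply (F6) to $H\subseteq E$, and pull back along $Y\to Y^*$. We obtain an affine scheme $V^*$, étale over $Y\times\mathbb A^r$, to which $(g,\lambda)$ lifts.

We next show that $(g,\lambda+\delta)$ lifts to $V^*$ for all small $\delta$. This is a form of the implicit function theorem; compare [9, §5.4]. The space $Q=V^*\times_Y\operatorname{Spec}\Lambda$ is étale over $\mathbb A^r_\Lambda$. In coordinates $z$ centred at $\lambda$, it has a section over $z=0$.

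Let $R_N$ be the $t$-adic completion of $R[z/t^N]$, and put $\Lambda_\infty=\varinjlim_NR_N[1/t]$. Let $I$ be the kernel of the evaluation $\Lambda_\infty\to\Lambda$ at $z=0$. Let $I_N\subseteq tR_N$ be the ideal of elements of $tR_N$ with zero constant term. Each pair $(R_N,I_N)$ is henselian, and $I=\varinjlim I_N$. Being henselian depends only on the ideal as a non-unital ring, and passes to filtered colimits [17, Tag 09XI]. So $(\Lambda_\infty,I)$ is henselian.

The section therefore extends over $\Lambda_\infty$ [17, Tag 09ZH], and hence over some $R_N[1/t]$. Evaluating it gives a lift of $(g,\lambda+\delta)$ for every $\delta\in(t^NR)^r$.

By density, we can choose $\delta$ so that $\lambda+\delta=g^*h$ with $h\in\Gamma(Y)^r$. The pullback of $V^*$ along the graph of $h$ is affine, is étale over $Y$, and receives $g$. ∎

### 5.3 Effective descent for quasi-separated spaces

We return to an arbitrary ring map $A\to B$. The next proposition treats the analogue of the Laurent covers of rigid geometry.

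**Proposition 5.5.** *Let $A\to B$ be pure, let $X$ be a qcqs datum, and let $s,t\in\Gamma(X)$. Let $\widetilde X\subseteq X\times\mathbb P^1$ be given by $tx=sy$. If $\widetilde X$ is effective, so is $X$.*

*Proof.* The datum $X_1$ is isomorphic to the locus $y=0$ in $\widetilde X$, and $X^\circ\cong\widetilde X^\circ$. So both are effective. Replace $X$ by the datum $P$ of Proposition 4.4. By Proposition 3.3(2), $\widetilde X$ remains effective.

We may thus assume that $X_1$ is affine and that $\Gamma(X)\to\Gamma(X_1)$ is onto. Then each $X_n$ is affine by Lemma 2.4, and $\Gamma(X)\to\Gamma(X_n)$ is onto.

Let $\mathcal T$ be the ideal of $t$-power torsion on the space $\widetilde X$, and let $W$ be the closed subspace it defines. Then $W^\circ=X^\circ$, and $W_n\subseteq\widetilde X_n\subseteq\mathbb P^1_{X_n}$ are closed immersions. Let $R$ and $\gamma\colon Z\to W$ be as in Lemma 5.3.

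*Step 1: $\Gamma(W)\to\Gamma(W_n)$ is onto.* The ideal of $\widetilde X_n$ in $\mathbb P^1_{X_n}$ is a quotient of $\mathcal O(-1)$, so it has no $H^1$. Hence $\Gamma(X)\to\Gamma(\widetilde X_n)$ is onto. Since $W$ is $t$-torsion-free, we have exact sequences
$$0\to\mathcal T/t^n\mathcal T\to\mathcal O_{\widetilde X_n}\to\mathcal O_{W_n}\to0.$$
Torsion quasi-coherent sheaves on $\widetilde X$ have no $H^2$, because they are unions of sheaves on the $\widetilde X_m$. So $H^1(\mathcal T)\to H^1(\mathcal T/t^n\mathcal T)$ is onto. Also $H^1(\mathcal T)$ is $t$-power torsion.

Given $f\in\Gamma(W_n)$, lift its boundary to $\tau\in H^1(\mathcal T)$, and choose $m$ with $t^m\tau=0$. Multiplication by $t^m$ maps the sequence for $n$ to the sequence for $n+m$. So $t^mf\in\Gamma(W_{n+m})$ has zero boundary, and it is the image of some $h\in\Gamma(X)$. On $W$ we have $h=t^mh_1$, and $h_1$ lifts $f$.

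*Step 2: an étale neighbourhood of $W_1$.* By Step 1, $\Gamma(W^\circ)$ has dense image in $R[1/t]$. By Lemma 5.4, $Z^\circ\to W^\circ$ factors through an affine scheme $V$ étale over $W^\circ$.

This factorization is a section of the étale morphism $V\times_{W^\circ}Z^\circ\to Z^\circ$, hence an open immersion. Glue $Z$ to $V\times_{W^\circ}Z^\circ$ along $Z^\circ$. The result is étale over $Z$ and is an isomorphism over $Z_1$. By (F8), it glues with $V$ to an étale morphism $M\to W$ with $M_1=W_1$ and $M^\circ=V$.

*Step 3: an affine chart of $X$.* The morphism of data $p\colon W\to X$ is representable by schemes and proper, and is an isomorphism over $X^\circ$. Put $N=p_*M$. Since pushforward commutes with base change, $N^\circ=V$ and $N_1=X_1$.

Thus $N'_1$ and $(N')^\circ$ are affine. The map $\Gamma(N')\to\Gamma(N'_1)$ is onto, because already $\Gamma(X)\otimes_AB\to\Gamma(X_1')$ is onto. By Lemma 2.4, $N'$ is affine. So $N$ and $X^\circ$ are effective data which form an étale cover of $X$. We conclude by Proposition 3.3(3). ∎

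We can now prove the main theorem. The reduction to valuation rings follows a pattern familiar from [8, 14].

**Theorem 5.6.** *For a ring map $A\to B$, the following are equivalent:*

1. *$A\to B$ is pure.*
2. *The functor $Y\mapsto Y'$ is an equivalence from quasi-separated algebraic spaces over $A$ to quasi-separated descent data for $A\to B$.*

*Proof.* Assume (2). Let $M$ be an $A$-module and let $m\in M$ satisfy $m\otimes1=0$ in $M\otimes_AB$. On the spectrum of the square-zero extension $A\oplus M$, the functions $m$ and $0$ define two morphisms to $\mathbb A^1_A$. They agree over $B$, so $m=0$.

Assume (1). Full faithfulness is Proposition 3.3(1). By Lemma 4.2 and Proposition 3.3(3), it remains to show that every qcqs datum $X$ is effective. Call an $A$-algebra $C$ *bad* if $X_C$ is not effective. We have four facts.

(a) *A filtered colimit of bad algebras is bad.* This is Lemma 4.1.

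(b) *If $C$ is bad and $s,t\in C$, then $C[z]/(tz-s)$ or $C[z]/(sz-t)$ is bad.* Otherwise both standard charts of $\widetilde{X_C}$ are effective. Then $\widetilde{X_C}$ is effective, and so is $X_C$ by Proposition 5.5.

(c) *If $C$ is bad, so is $C_{\mathrm{red}}$.* By (a) and induction, it suffices to show that $C/t$ is bad when $t$ is nilpotent. Otherwise Proposition 4.4 applies to $X_C$. The resulting datum $P$ equals $P_n$ for large $n$, so it is affine by Lemma 2.4. Then $X_C$ is effective.

(d) *No valuation ring $O$ is bad.* Let $C$ be the quotient of $B\otimes_AO$ by its torsion. The datum $X_C$ is affine over $X_B$, so it is effective. By Lemma 4.1, $X_{C_0}$ is effective for some finitely generated subalgebra $C_0\subseteq C$. By Lemma 2.3(2), $C_0$ is faithfully flat over $O$. It is finitely presented, being flat and of finite type over a valuation ring [17, Tag 053E]. By Proposition 3.3(3), $X_O$ is effective.

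Suppose that $A$ is bad. By (a), (b) and transfinite recursion, every bad algebra $C$ maps to a bad algebra in which any two elements of $C$ are comparable under divisibility. Iterating this countably many times gives a bad algebra $C_\infty$ in which any two elements are comparable.

The zero ring is not bad, so $C_\infty\ne0$. Its ideals are totally ordered, so its nilradical is prime and $(C_\infty)_{\mathrm{red}}$ is a valuation ring. This contradicts (c) and (d). ∎

**Corollary 5.7.** *Quasi-separated algebraic spaces satisfy effective fpqc descent. Every fpqc torsor under a quasi-separated group algebraic space is an algebraic space. If the group is flat and locally of finite presentation, the torsor is fppf locally trivial.*

*Proof.* By Zariski gluing, the first claim reduces to a faithfully flat map of rings, where Theorem 5.6 applies. A torsor gives a descent datum over any trivializing cover, and the descended space represents it. Under the last hypothesis, this space is an fppf cover of the base which trivializes the torsor. ∎

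Theorem 5.6 is a geometric counterpart of the almost Barr-exactness proved in [2]: a ring map along which morphisms of quasi-separated spaces descend also descends the spaces themselves. Theorem 5.2 shows that quasi-separatedness cannot be dropped from Theorem 5.6 or Corollary 5.7, even for smooth commutative groups. The base ring of that example is not Noetherian, and we do not decide whether such an example exists over a Noetherian base.
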